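\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\BMO}{\mathrm{BMO}^{-1}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[The Koch--Tataru theorem for rough densities]{The Koch--Tataru theorem for density patches and other rough densities}
\author{Claude}
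\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence and uniqueness for the inhomogeneous incompressible Navier--Stokes equations in $\R^3$ when the initial momentum is small in $\BMO$ and the initial density takes two arbitrary positive values on the two sides of a Lipschitz interface. The same holds for small jumps across fractal interfaces, and for densities that are constant at infinity and have modulus of continuity $c/\log(1/r)$. We show that this modulus is optimal. The result is part of a more general statement, which also covers the data of the existence theorem of R.~Danchin and I.~Vasilyev and gives uniqueness for them.
\end{abstract}
\maketitle

\section*{Introduction}

The density $\rho$, velocity $u$ and pressure $P$ of a viscous incompressible fluid filling the space obey
\begin{equation}\label{INS}
\begin{cases}
\partial_t(\rho u)+\div(\rho u\otimes u)-\Delta u+\nabla P=0,\\
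\partial_t\rho+\div(\rho u)=0,\\
\div u=0
\end{cases}
\qquad\hbox{in }\ \R^3\times\R_+ .
\end{equation}
Two immiscible liquids of equal viscosity correspond to a density with two values, called a \emph{density patch}. The system is invariant under the change of unknowns
\[
\rho_\lambda(x,t)=\rho(\lambda x,\lambda^2t),\qquad u_\lambda(x,t)=\lambda u(\lambda x,\lambda^2t),\qquad P_\lambda(x,t)=\lambda^2P(\lambda x,\lambda^2t),
\]
and norms with the same invariance are called critical.

For $\rho\equiv1$, global well-posedness for small critical data goes back to H.~Fujita and T.~Kato \cite{FK}. H.~Koch and D.~Tataru \cite{KT} proved it in $\BMO$, and it fails in the larger space $\dot B^{-1}_{\infty,\infty}$ \cite{BP}. For variable density, the critical theory begins with \cite{D03}, and small discontinuities of the density were allowed in \cite{DM,HPZ}. The results closest to ours are the following.
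\begin{itemize}
\item For bounded densities with large variations, \eqref{INS} is globally well-posed if $u_0$ is small in $\dot B^{1/2}_{2,1}$ \cite{Z,DW}, in $\dot H^{1/2}$ \cite{HSWZ} or in $\dot B^{1/2}_{2,\infty}$ \cite{HSWZZ}.
\item R.~Danchin and I.~Vasilyev \cite{DV} proved global existence when $\|\rho_0-1\|_{L^\infty}$ is small and $u_0$ is small in a subspace $U_\alpha$ of $\BMO$ with regularity $\alpha\in(0,1/2]$. They left open uniqueness and the case of $\BMO$ itself.
\item T.~Hao, F.~Shao, D.~Wei, P.~Zhang and Z.~Zhang \cite{HSWZZ} proved global existence when $\|\rho_0-1\|_{L^\infty}$ is small and the momentum is small in $\dot B^{-1+3/p}_{p,\infty}$, $3<p<\infty$, with uniqueness for $p<6$.
\item R.~Hu, Q.-H.~Nguyen, F.~Shao, D.~Wei, P.~Zhang and Z.~Zhang \cite{HN} proved global existence for $\rho_0\in C^2$ and $u_0\in L^2\cap\BMO$, if $\|\rho_0-1\|_{L^\infty}+\|u_0\|_{\BMO}$ is small in terms of $\|\rho_0\|_{C^2}+\|u_0\|_{L^2}$. They state uniqueness, and the removal of the dependence on these two norms, as open problems.
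\end{itemize}

We obtain the full Koch--Tataru theorem, that is, existence, uniqueness and Lipschitz dependence for all small data in $\BMO$, for a class of densities that contains every Lipschitz patch, whatever the size of the jump. We also show that some assumption on the density is necessary, and we determine exactly which moduli of continuity suffice.

\section{The main result}

For a ball $B$ we denote by $f_B$ the mean of $f$ on $B$, and we set
\[
\av f_B:=\bigl((|f|^2)_B\bigr)^{1/2},\qquad \osc(f,B):=\av{f-f_B}_B .
\]
Our spaces depend on a parameter $\kappa\in[0,1)$. The main case is $\kappa=0$. For $r>0$ let
\[
|f|_r:=\sup_{x\in\R^3,\ R\geq r}(R/r)^\kappa\av f_{B(x,R)} .
\]

\begin{defin}
The spaces $T_\kappa\supset X_\kappa\supset Z_\kappa$ of functions on $\R^3\times\R_+$ are defined by the norms
\begin{align*}
\|u\|_{T_\kappa}&:=\sup_{r>0}\Bigl|\Bigl(\int_0^{r^2}|u(t)|^2dt\Bigr)^{1/2}\Bigr|_r,\qquad
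\|u\|_{X_\kappa}:=\|u\|_{T_\kappa}+\|\sqrt t\,u\|_{L^\infty},\\
\|u\|_{Z_\kappa}&:=\|u\|_{X_\kappa}+\|t\nabla u\|_{L^\infty}
+\operatorname*{ess\,sup}_{\lambda>0}\sup_{x}\bigl(\|\nabla^2u_\lambda(1)\|_{L^6(B(x,1))}+\|\partial_tu_\lambda(1)\|_{H^1(B(x,1))}\bigr).
\end{align*}
The space $V_\kappa$ consists of the tempered distributions $m$ with $\|m\|_{V_\kappa}:=\|e^{t\Delta}m\|_{T_\kappa}<\infty$.
\end{defin}

These norms are critical. The space $T_0$ is the parabolic tent space $\mathbb T^{\infty,2}$, the space $X_0$ is that of Koch and Tataru, and
\[
V_0=\BMO .
\]
H\"older's inequality gives $\dot B^{-1+3/p}_{p,\infty}\hookrightarrow V_{3/p}$ for $3<p<\infty$. Every $V_\kappa$ contains the Morrey space $\mathcal M$ defined by $\av m_{B(x,R)}\leq C/R$. This space is stable under the Leray projector $\PP$ and under multiplication by bounded functions. It contains $L^{3,\infty}$ and, by \cite[Lemma 2]{DV}, the spaces $U_\alpha$.

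A discontinuous density cannot multiply a general element of $\BMO$. As in \cite{Lions,HSWZZ}, we therefore prescribe a divergence-free momentum $m_0$, which stands for $\PP(\rho_0u_0)$. We use the convention $\div(a\otimes u)=\sum_j\partial_j(a^ju)$.

\begin{defin}\label{d:sol}
Let $\theta\in(0,1)$. A space-time distribution $P$ has \emph{growth} $\theta$ if $\langle P,\phi(\cdot-x,\cdot)\rangle=O(|x|^\theta)$ as $|x|\to\infty$, for every test function $\phi$.

A \emph{$\theta$-solution} of \eqref{INS} with data $(\rho_0,m_0)$ is a triple $(\rho,u,P)$, with $\rho\in L^\infty$, $u\in X_\kappa$ and $\div u=0$, such that:
\begin{itemize}
\item for every continuous $\beta$, the function $\beta(\rho)$ is a weak solution of $\partial_t\beta(\rho)+\div(\beta(\rho)u)=0$ with initial value $\beta(\rho_0)$;
\item $P$ is supported in $\{t\geq0\}$ and has growth $\theta$ and, with $u$ extended by $0$ for $t<0$,
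\[
\partial_t(\rho u)+\div(\rho u\otimes u)-\Delta u+\nabla P=m_0\,\delta_{t=0}\quad\hbox{in }\ \mathcal D'(\R^3\times\R).
\]
\end{itemize}
\end{defin}

A growth condition is needed even for $\rho\equiv1$, to exclude $u=c(t)$, $P=-c'(t)\cdot x$.

Finally, let $I_r(x)$ be the smallest closed interval containing the essential range of $\rho_0$ on $B(x,r)$. Its length is denoted by $\omega_r(x)$. In the next statement, $c(\cdot)$ denotes small positive constants.

\begin{theorem}\label{t:main}
Let $\kappa\in[0,1)$ and $\Lambda\geq1$. Assume that $\Lambda^{-1}\leq\rho_0\leq\Lambda$ and that one of the following conditions holds.
\begin{enumerate}
\item[(i)] $\rho_0=\rho_+\one_\Omega+\rho_-\one_{\R^3\setminus\Omega}$, where $\rho_\pm$ are constants and $\Omega$ is a bounded open set with Lipschitz boundary or the epigraph of a Lipschitz function.
\item[(ii)] $\rho_0$ is constant outside a ball, and $\limsup_{r\to0}\|\omega_r\|_{L^\infty}\log(1/r)<c(\Lambda)$.
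\item[(iii)] For some $s\in[0,1)$ with $s+\kappa>0$, we have $\av{\omega_r}_{B(x,R)}\leq c(\Lambda,s,\kappa)(r/R)^s$ for all $x$ and all $r\leq R$.
\end{enumerate}
Then there exist $\theta\in(0,1)$ and $\eps_0,C>0$ with the following properties. For every divergence-free $m_0$ with $\|m_0\|_{V_\kappa}\leq\eps_0$, System \eqref{INS} has a global $\theta$-solution such that
\[
\|u\|_{Z_\kappa}\leq C\|m_0\|_{V_\kappa},
\]
and $\rho(t)$ is the composition of $\rho_0$ with a measure preserving map. The triple $(\rho,u,\nabla P)$ is unique among the $\theta$-solutions with $\|u\|_{X_\kappa}\leq2C\eps_0$. The solutions corresponding to two such momenta satisfy
\[
\|\tilde u-u\|_{T_\kappa}\leq C\|\tilde m_0-m_0\|_{V_\kappa}.
\]
\end{theorem}

\begin{rem}
(1) With $\kappa=0$ this is the Koch--Tataru theorem. In (i), neither the ratio $\rho_+/\rho_-$ nor the Lipschitz constant is restricted. Condition (iii) allows small jumps across any interface whose $r$-neighbourhood occupies a fraction $O((r/R)^{2s})$ of each ball of radius $R$, for some $s>0$.

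(2) For $s=0$ and $\kappa>0$, condition (iii) holds as soon as $\|\rho_0-1\|_{L^\infty}$ is small. Since $\|\PP(\rho_0u_0)\|_{V_\kappa}\lesssim\|u_0\|_{U_\alpha}$, this covers the data of \cite[Theorem 1]{DV}. The solution is the same, see the end of Section \ref{s:proof}. It also covers the Besov data of \cite{HSWZZ} for all $3<p<\infty$.

(3) Suppose that $\rho_0$ is Lipschitz and constant outside a ball. Then it is a multiplier of $\BMO$, and (ii) applies to all small $u_0\in\BMO$. For such densities this removes from \cite{HN} the finite energy assumption and the smallness of $\rho_0-1$, and adds uniqueness. On the other hand, \cite{HN} needs no condition on $\rho_0$ at infinity.
\end{rem}

The logarithm in (ii) cannot be improved.

\begin{theorem}\label{t:sharp}
Let $\varpi$ be a concave modulus of continuity. Let $\mathcal C_c$ be the set of densities with values in $[1/2,2]$, equal to $1$ outside the unit ball, and such that $|\rho_0(x)-\rho_0(y)|\leq c\,\varpi(|x-y|)$. The conclusion of Theorem \ref{t:main} with $\kappa=0$ holds for all $\rho_0\in\mathcal C_c$, for some $c>0$, if and only if
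\begin{equation}\label{loghol}
\limsup_{r\to0}\varpi(r)\log(1/r)<\infty .
\end{equation}
More precisely, if \eqref{loghol} fails, then each $\mathcal C_c$ contains a density for which there are no $\theta,\eps_0,C$ such that every divergence-free $m_0\in C_c^\infty$ with $\|m_0\|_{\BMO}\leq\eps_0$ generates a $\theta$-solution with $\|u\|_{X_0}\leq C\|m_0\|_{\BMO}$.
\end{theorem}

We prove Theorem \ref{t:main} for all densities that are \emph{admissible} in the sense of Definition \ref{d:adm} below. We do not claim that admissibility is necessary for an individual density.

Let us describe the proof. In \cite{DV}, the term $(\rho-1)\partial_tu$ is a small perturbation in a tent space on which $\PP$ is bounded. Here it is not small, and $\PP$ is not bounded on $T_0$. We proceed as follows.
\begin{enumerate}
\item[1.] Particles move by less than $r$ before time $r^2$, so that $|\rho-\rho_0|\leq\omega_r$ up to that time. Consequently, in the elliptic equation for the pressure, the top order terms carry the factor $\omega_r$. Admissibility says that such terms are small at scales much larger than $r$.
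\item[2.] Local energy estimates then give maximal regularity in uniformly local spaces. Applied to a time primitive of $u$, this gives the tent space bound. Applied to $u$ and to its material derivative, it gives the rest of the $Z_\kappa$ norm.
\item[3.] The difference of two densities is estimated by duality, again with the factor $\omega_r$. This yields a contraction in $T_\kappa$.
\end{enumerate}
Several ingredients are borrowed. The use of tent spaces follows \cite{KT,AF,DV}. Uniformly local energy estimates are in the spirit of \cite{LR}, and estimates on the material derivative come from \cite{Hoff,PZZ}. Differences of densities are measured in negative norms in \cite{DW,HSWZ}, and the loss $(t/s)^\eps$ for the flow is used in \cite{HN}. Isolating a pressure estimate as an admissibility condition is reminiscent of \cite{AG}. For (i) we combine the De Giorgi--Nash theorem with a Rellich identity, the tool used for transmission problems in \cite{EFV}.

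Section \ref{s:key} contains the linear estimates, and Section \ref{s:proof} the proof of existence and uniqueness. Admissibility is checked in Section \ref{s:adm}, using two elliptic lemmas from the Appendix. Theorem \ref{t:sharp} is proved in Section \ref{s:sharp}.

From now on we drop the index $\kappa$. The letter $C_0$ denotes constants that depend only on $\Lambda$. We fix a nonnegative $\varphi\in C_c^\infty(B(0,1))$ with integral $1$ and put $\varphi_\ell=\ell^{-3}\varphi(\cdot/\ell)$.

\section{The key inequalities}\label{s:key}

We regard a function $f$ on $\R^3\times(0,1)$ as a function of $x$ with values in $\cH:=L^2(0,1)$, and we then write $\|f\|_r$ instead of $|f|_r$. Thus $\|u\|_T=\sup_\lambda\|u_\lambda\|_1$. The following standard facts apply to both norms.

Convolution with an integrable kernel is bounded, and
\begin{equation}\label{scales}
(R/r)^\kappa|f|_R\leq|f|_r\leq(R/r)^{3/2}|f|_R\quad\hbox{for }\ r\leq R.
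\end{equation}
If $\av f_{B(x,\ell)}\leq\av g_{B(x,2\ell)}$ for all $x$, then integrating the square in $x$ gives $\av f_{B(x,R)}\leq C_0\av g_{B(x,4R)}$ for $R\geq\ell$. So local estimates imply estimates in our norms.

Let $S_\ell$ be a smooth Fourier cut-off to $|\xi|\leq1/\ell$, with symbol equal to $1$ near the origin. The product of $1-S_1$ with a smooth homogeneous multiplier of degree $\leq0$ is bounded on $L^2$, and its kernel decreases rapidly away from the origin. It is thus bounded for $|\cdot|_1$. As $S_1\PP\div$ has an integrable kernel, we get
\begin{equation}\label{Pdiv}
|\PP\div G|_1\leq C_0\bigl(|G|_1+|\div G|_1\bigr).
\end{equation}

If $w\in L^2_{loc}$, $\div w=0$ and $-\Delta w+\nabla q=F$, then
\begin{equation}\label{stokes}
\|w\|_{W^{2,p}(B(x,1))}\leq C_0\bigl(\|F\|_{L^p(B(x,2))}+\|w\|_{L^2(B(x,2))}\bigr),\qquad p=2,6.
\end{equation}
This follows from interior regularity for $-\Delta\curl w=\curl F$ and $-\Delta w=\curl\curl w$.

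\subsection{Admissible densities}

Set $b:=1/\rho_0$ and $\cL:=\div(b\nabla\,\cdot)$. By the De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}, there is $\gamma=\gamma(\Lambda)\in(0,1)$ such that, if $\cL q=\div F$ in $B(x,R')$ and $R\leq R'$, then
\begin{equation}\label{DGN}
\osc(q,B(x,R))\leq C_0(R/R')^\gamma\bigl(\osc(q,B(x,R'))+R'\|F\|_{L^\infty}\bigr).
\end{equation}
This comes from a pointwise H\"older bound, so it also holds for $\cH$-valued functions.

We call $\theta\in(0,1)$ a \emph{Liouville exponent} if every solution of $\cL q=0$ in $\R^3$ which is $O(|x|^\theta)$ is constant. By local boundedness, it is equivalent to assume $\av q_{B(x,1)}=O(|x|^\theta)$. By \eqref{DGN}, every $\theta<\gamma$ is a Liouville exponent.

A \emph{dipole of size} $R$ is a solution $\psi\in\dot H^1(\R^3)$ of $-\cL\psi=g$, where $g$ has mean zero, is supported in a ball $B$ of radius $R$, and satisfies $\|g\|_{L^2}\leq R^{-1}|B|^{-1/2}$. Note that $R^{-1}\osc(q,B)$ is the supremum of $\int qg$ over these $g$.

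\begin{defin}\label{d:adm}
Let $\eta=\eta(\Lambda)\in(0,1)$ be the constant fixed in the proof of Lemma \ref{l:MR}. A density with $\Lambda^{-1}\leq\rho_0\leq\Lambda$ is \emph{admissible} if there are constants $L\geq1/\eta$ and $L'$ and a Liouville exponent $\theta$ such that, for every dipole $\psi$ of size $R$ and every $h$,
\begin{align}
\int\omega_r|h||\nabla\psi|\,dx&\leq\eta\,|h|_R&&\hbox{if }\ R\geq Lr,\label{A1}\\
\int\omega_r|h||\nabla\psi|\,dx&\leq L'(r/R)^{1-\theta}|h|_r&&\hbox{if }\ R\geq r\geq1.\label{A2}
\end{align}
\end{defin}

Condition \eqref{A2} serves only to identify the pressure. Since $\omega_r$ increases with $r$, it extends to $r\geq r_*$ for any $r_*>0$, with another constant. So the dilates of $\rho_0$ are admissible with the same $L$ and $\theta$.

\begin{prop}\label{p:adm}
The densities of Theorem \ref{t:main} are admissible.
\end{prop}

This is proved in Section \ref{s:adm}. Until then, $\rho_0$ is any admissible density. The constants implied by $\lesssim$ depend only on $\Lambda,\kappa,L$, so they are not affected by scaling. Constants denoted by $C'$ may also depend on $\theta$ and $L'$.

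\subsection{Estimating the pressure}

In this subsection and the next one, $\rho$ is any measurable function such that
\begin{equation}\label{rho}
\Lambda^{-1}\leq\rho\leq\Lambda\quad\hbox{and}\quad|\rho-\rho_0|\leq\omega_1\quad\hbox{on }\ \R^3\times(0,1).
\end{equation}
Source terms are measured by
\begin{gather*}
N(f):=\|f\|_1+\sup_{\ell\geq1}\ell\,\|e^{\ell^2\Delta}f\|_\ell,\\
\|f\|_Y:=\inf\bigl\{N(f')+\|z'\|_1+\|h'\|_1:\ f=f'+\rho_0z'+\omega_1h',\ \div z'=0\bigr\}.
\end{gather*}
We have $\|f\|_1\lesssim\|f\|_Y\leq N(f)$ and
\begin{equation}\label{Y}
\|\rho z\|_Y\lesssim\|z\|_1\ \hbox{ if }\div z=0,\qquad
\|\div G\|_Y+\|\rho\div G\|_Y\lesssim\|G\|_1+\|\div G\|_1 .
\end{equation}
For the last term, put $\rho_1=\rho_0*\varphi$, write
\[
\rho\div G=\div(\rho_1G)-\nabla\rho_1\cdot G+(\rho-\rho_1)\div G,
\]
and use $|\nabla\rho_1|+|\rho-\rho_1|\lesssim\omega_1$.

\begin{lemma}\label{l:P}
Let $q$ have growth $\theta$ on $\R^3\times(0,1)$ and satisfy $\nabla q=f+\curl A+\rho z$ with $\div z=0$. Assume that $\|f\|_Y$ and $K:=\|(A,\curl A,z)\|_L$ are finite. Then
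\begin{gather}
[q]:=\sup_{x,\ R\geq L}(R/L)^\kappa R^{-1}\osc(q,B(x,R))\leq C_0\eta K+C\|f\|_Y,\label{P1}\\
\osc(q,B(x,R))\leq C'R^\theta(K+\|f\|_Y)\quad\hbox{for }\ R\geq1,\label{P2}
\end{gather}
where $C$ depends only on $\Lambda,\kappa,L$.
\end{lemma}

\begin{proof}
Below, $B_R$ is any ball of radius $R$.

\emph{Step 1.} Let $\ell\geq1$ and $\|h\|_\ell<\infty$. We claim that $\cL q=\div(\omega_\ell h)$ has a solution in $H^1_{loc}(\R^3;\cH)$ such that
\begin{equation}\label{P3}
\osc(q,B_R)\leq
\begin{cases}C_0\eta R\|h\|_R&\hbox{if }R\geq L\ell,\\ C'\ell(R/\ell)^\theta\|h\|_\ell&\hbox{if }R\geq\ell.\end{cases}
\end{equation}
First, \eqref{A1} and \eqref{A2} hold for $\cH$-valued dipoles, up to an absolute factor. Indeed, let $g_i,\psi_i$ be the coordinates of $g,\psi$ in an orthonormal basis, and let $\epsilon_i$ be random signs. Khinchin's inequality gives $|\nabla\psi|_{\cH}\leq C_0\mathbb E|\sum\epsilon_i\nabla\psi_i|$, while $\mathbb E\|\sum\epsilon_ig_i\|_{L^2}\leq\|g\|_{L^2}$.

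Now let $q^k\in\dot H^1$ solve the equation with $h\one_{B(0,k)}$ in place of $h$. Then $\int q^kg=\int_{B(0,k)}\omega_\ell h\cdot\nabla\psi$, so $q^k$ satisfies \eqref{P3}. By Caccioppoli's inequality the $q^k$ are bounded in $H^1_{loc}$ modulo constants. A weak limit proves the claim.

The claim also applies to the source $\div(b\curl A)$. Indeed, $b_\ell=b*\varphi_\ell$ satisfies $|b-b_\ell|+\ell|\nabla b_\ell|\leq C_0\omega_\ell$, whence
\begin{equation}\label{P4}
b\curl A=\curl(b_\ell A)+\omega_\ell h\quad\hbox{with}\quad|h|\leq C_0\bigl(|\curl A|+\ell^{-1}|A|\bigr).
\end{equation}

\emph{Step 2.} Let $N(f)\leq1$. We construct a solution of $\cL q=\div(bf)$ such that
\begin{equation}\label{P5}
\osc(q,B_R)\lesssim R^{1-\kappa}\quad\hbox{and}\quad\osc(q,B_R)\leq C'R^\theta\quad\hbox{for }\ R\geq1.
\end{equation}
Put $f_0=f-S_1f$ and $f_j=(S_{2^{j-1}}-S_{2^j})f$ for $j\geq1$. The function $S_\ell f$ is the convolution of $e^{\ell^2\Delta}f$ with a Schwartz kernel of scale $\ell$. Hence $\|S_\ell f\|_{L^\infty(\cH)}\lesssim\ell^{-1}$ and $f=\sum_j f_j$. Write
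\[
f_j=\curl A_j+\nabla p_j,\qquad A_j=-\Delta^{-1}\curl f_j,\qquad p_j=\Delta^{-1}\div f_j.
\]
With $\ell=2^j$, we have $\|(A_j,p_j)\|_\ell+\ell\|(\nabla A_j,\nabla p_j)\|_\ell\lesssim1$. Add $p_j$ to the solution given by \eqref{P3} and \eqref{P4} for $A=A_j$. This gives $q_j$ with $\cL q_j=\div(bf_j)$ and
\[
\osc(q_j,B_R)\lesssim(R/\ell)^{1-\kappa},\qquad\osc(q_j,B_R)\leq C'(R/\ell)^\theta\qquad\hbox{for }\ R\geq\ell.
\]
(For $\ell\leq R\leq L\ell$ we used the concentric ball of radius $L\ell$.) For $1\leq R<\ell$, the bound $\|f_j\|_{L^\infty(\cH)}\lesssim\ell^{-1}$ and \eqref{DGN} give $\osc(q_j,B_R)\lesssim(R/\ell)^\gamma$. All these bounds are summable over the relevant $j$. So $\sum q_j$ converges modulo constants in $L^2_{loc}$, hence in $H^1_{loc}$, and satisfies \eqref{P5}.

\emph{Step 3.} Let $q$ be as in the statement. After subtracting a distribution of $t$ alone, $q$ belongs to $H^1_{loc}(\R^3;\cH)$. Decompose $f$ as in the definition of $Y$, and write $\rho z=\rho_0z+\omega_1h$ with $|h|\leq|z|$. We multiply $\nabla q$ by $b$ and take the divergence. The terms $\rho_0z$ and $\rho_0z'$ disappear, and
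\[
\cL q=\div\bigl(bf'+b\curl A+\omega_1b(h+h')\bigr).
\]
Steps 1 and 2, together with \eqref{scales}, provide a solution $q^*$ of this equation that satisfies \eqref{P1} and \eqref{P2}. Comparing means on balls of dyadic radii, we get $\av{q^*}_{B(x,1)}=O(|x|^\theta)$.

Let $\zeta\in C_c^\infty(0,1)$. The function $\int q\zeta\,dt$ obeys the same bound, by the growth assumption, $\|\nabla q\|_1<\infty$ and Poincar\'e's inequality. As $\theta$ is a Liouville exponent, $\int(q-q^*)\zeta\,dt$ is constant. Hence $\nabla q=\nabla q^*$.
\end{proof}

\subsection{Maximal regularity}

\begin{lemma}\label{l:MR}
Let $\rho$ satisfy \eqref{rho}, let $q$ have growth $\theta$, and assume that $\|\partial_tw\|_1$ and $\|f\|_Y$ are finite and
\[
\rho\partial_tw-\Delta w+\nabla q=f,\qquad\div w=0\quad\hbox{in }\ \R^3\times(0,1),\qquad w(0)=0.
\]
Then
\[
\|(w,\nabla w,\nabla^2w,\partial_tw,\nabla q)\|_1+\sup_{0\leq t\leq1}|(w,\nabla w)(t)|_1\lesssim\|f\|_Y,
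\]
and $\osc(q,B(x,R))\leq C'R^\theta\|f\|_Y$ for $R\geq1$.
\end{lemma}

\begin{proof}
We have $|w(t)|_L\leq\|\partial_tw\|_L$, so \eqref{stokes} gives
\begin{equation}\label{M1}
\|(w,\nabla w,\nabla^2w)\|_L\leq C_0\bigl(\|f\|_L+\|\partial_tw\|_L\bigr).
\end{equation}
Since $\nabla q=f-\curl\curl w-\rho\partial_tw$, Lemma \ref{l:P} yields
\[
[q]\leq C_0\eta\|\partial_tw\|_L+C\|f\|_Y.
\]
Let $B$ be a ball of radius $R\geq L$. Let $\chi\in C_c^\infty(2B;[0,1])$ be equal to $1$ on $B$, with $|\nabla\chi|\leq2/R$. By \eqref{M1} we may test the equation with $\chi^2\partial_tw$, and we find
\[
\int_0^t\!\!\int\chi^2\rho|\partial_tw|^2+\frac12\int\chi^2|\nabla w(t)|^2
=\int_0^t\!\!\int\bigl(\chi f-2\nabla\chi\cdot\nabla w+2(q-q_{2B})\nabla\chi\bigr)\cdot\chi\partial_tw .
\]
We apply Young's inequality, multiply by $(R/L)^{2\kappa}/|B|$ and take the supremum over $B$ and $t$. This gives
\begin{align*}
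\|\partial_tw\|_L+\sup_t|\nabla w(t)|_L&\leq C_0\bigl(\|f\|_L+L^{-1}\|\nabla w\|_L+[q]\bigr)\\
&\leq C_0\eta\|\partial_tw\|_L+C\|f\|_Y,
\end{align*}
where we used \eqref{M1} and $L^{-1}\leq\eta$. The last constant $C_0$ depends only on $\Lambda$, and we fix $\eta$ so that $C_0\eta\leq1/2$. The first term is then absorbed. We conclude by \eqref{M1}, \eqref{scales} and \eqref{P2}.
\end{proof}

\subsection{The Stokes system and the transport equation}

For a matrix field $F$ such that $tF$ is bounded, set
\[
\cA F(t):=\int_0^te^{(t-s)\Delta}\PP\div F(s)\,ds,\qquad
\|F\|_*:=\sup_{x,r}r^{-3}\int_0^{r^2}\!\!\int_{B(x,r)}|F|+\|\sqrt tF\|_T .
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{prod}
\|a\otimes u\|_*+\|u\otimes a\|_*\lesssim\|a\|_X\|u\|_T.
\end{equation}

\begin{lemma}\label{l:S}
Let $m\in V$ be divergence-free and let $v=e^{t\Delta}m-\cA F$. Then
\begin{gather}
\|v\|_T+N(v)\lesssim\|m\|_V+\|F\|_*,\label{S1}\\
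|e^{\ell^2\Delta}m|_\ell+\|e^{\ell^2\Delta}m\|_{L^\infty}\lesssim\ell^{-1}\|m\|_V\quad\hbox{for all }\ \ell>0.\label{S2}
\end{gather}
Moreover $\partial_tv-\Delta v+\nabla p=m\,\delta_{t=0}-\div F$, where, for each test function $\phi$,
\[
|\langle p,\phi(\cdot-x,\cdot)-\phi\rangle|\leq C_\phi\|F\|_*\log(2+|x|).
\]
\end{lemma}

\begin{proof}
For $\kappa=0$, the inequality $\|\cA F\|_T\lesssim\|F\|_*$ is the linear form of the Koch--Tataru estimate, proved by P.~Auscher and D.~Frey in \cite[Section 2]{AF}.

Let $\kappa>0$. By scaling, it is enough to bound $\|\cA F\|_1$. Put $r_j=2^{-j}$ and $F_j=F\one_{\{r_{j+1}^2<t<r_j^2\}}$. The kernel $k$ of $e^{t\Delta}\PP\div$ satisfies $|k(y,t)|\lesssim(\sqrt t+|y|)^{-4}$. By Young's inequality in $t$ and Minkowski's inequality in $y$,
\[
\|\cA F_j\|_1\leq\|F_j\|_1\int\bigl(\|k(y,\cdot)\|_{L^1(0,r_j^2)}+r_j\|k(y,\cdot)\|_{L^2(r_j^2,1)}\bigr)dy\lesssim(1+j)r_j\|F_j\|_1.
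\]
As $r_j\|F_j\|_1\lesssim r_j^\kappa\|\sqrt tF\|_T$, we can sum over $j\geq0$.

Next, let $0\leq t\leq\ell^2$, and define $\tilde v$ like $v$, with $F\one_{(0,t)}$ in place of $F$. For $t<s<t+\ell^2/2$ we have $e^{\ell^2\Delta}v(t)=e^{(t+\ell^2-s)\Delta}\tilde v(s)$. Averaging in $s$ gives the pointwise bound
\[
|e^{\ell^2\Delta}v(t)|\lesssim\ell^{-1}e^{\ell^2\Delta}\Bigl(\int_0^{2\ell^2}|\tilde v|^2ds\Bigr)^{1/2}.
\]
This proves the bound on $N(v)$ and, for $t=0$, \eqref{S2}.

Finally, $p=-\Delta^{-1}\div\div F$. Up to a constant, $x\mapsto\langle p,\phi(\cdot-x,\cdot)\rangle$ is a sum of double Riesz transforms of functions whose $W^{1,\infty}$ norm is at most $C_\phi\|F\|_*$. Its growth is therefore at most logarithmic.
\end{proof}

\begin{lemma}\label{l:T}
Let $|a|\leq\eps/\sqrt t$, and let $\rho$ satisfy the first condition of Definition \ref{d:sol} with $a$ in place of $u$. If $8\eps\sqrt t\leq r$, then $\rho(\cdot,t)$ takes its values in $I_r(x)$ almost everywhere on $B(x,r/2)$. In particular $|\rho(t)-\rho_0|\leq\omega_r$, and \eqref{rho} holds if $\eps\leq1/8$.
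\end{lemma}

\begin{proof}
Take $\beta=\operatorname{dist}(\cdot,I_r(x))$. Use the test function $\phi(|y-x|+2\eps\sqrt t)$, where $\phi$ is nonincreasing, equal to $1$ on $[0,3r/4]$ and to $0$ on $[r,\infty)$. Its derivative along $\partial_t+a\cdot\nabla$ is nonpositive. So its integral against $\beta(\rho)$, which vanishes initially, remains zero.
\end{proof}

\section{The proof of existence and uniqueness}\label{s:proof}

Given a divergence-free field $a$, consider the linear system
\begin{equation}\label{LIN}
\partial_t\rho+\div(\rho a)=0,\qquad\partial_t(\rho u)+\div(\rho a\otimes u)-\Delta u+\nabla P=m_0\delta_{t=0},\qquad\div u=0,
\end{equation}
with initial density $\rho_0$. Its $\theta$-solutions are defined as in Definition \ref{d:sol}. We write $D=\partial_t+a\cdot\nabla$.

Assume that $\|a\|_Z\leq1/8$. For $s,t>0$, let $\Phi_{s,t}(x)$ be the position at time $s$ of the trajectory of $a$ that passes through $x$ at time $t$. These maps preserve the measure and, for $s\leq t$,
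\begin{equation}\label{flow}
|\Phi_{s,t}(x)-x|\leq\sqrt t/4,\qquad|\nabla\Phi_{t,s}|\leq(t/s)^{1/8}.
\end{equation}
As $s\to0$, $\Phi_{s,t}$ converges uniformly to a measure preserving map $\Phi_{0,t}$.

\subsection{Solving the linear system}

\begin{prop}\label{p:lin}
There exist $\eps_1,C_1>0$ such that, if $\|a\|_Z\leq\eps_1$ and $m_0\in V$ is divergence-free, then \eqref{LIN} has a $\theta$-solution with $\rho(t)=\rho_0\circ\Phi_{0,t}$ and $\|u\|_Z\leq C_1\|m_0\|_V$.
\end{prop}

\begin{proof}
\emph{Step 1: regularization.} The field $m'=(S_{1/n}-S_n)m_0$ has its spectrum in an annulus, and $\|m'\|_V\lesssim\|m_0\|_V$. By \eqref{S2}, $\|m'\|_{L^\infty}$ and $|m'|_1$ are finite. Let $\chi$ satisfy $\chi(0)=1$ and $\hat\chi\in C_c^\infty$, and set $m^n=\PP(\chi(\cdot/R_n)m')$. For large $R_n$ this is a Schwartz field.

On a fixed annulus, $e^{t\Delta}\PP$ acts by a kernel that is $O(e^{-ct}(1+|x|)^{-5})$. Commuting it with $\chi(\cdot/R_n)$ gives
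\[
|e^{t\Delta}m^n-\chi(\cdot/R_n)e^{t\Delta}m'|\leq C_nR_n^{-1}e^{-t/C_n}(1+|\cdot|)^{-4}*|m'|.
\]
For fixed $n$, the right-hand side is $O(R_n^{-1})$ in $T\cap L^\infty$. So we can choose $R_n$ such that $\|m^n\|_V\lesssim\|m_0\|_V$ and $e^{t\Delta}m^n\to e^{t\Delta}m_0$ locally uniformly in $\{t>0\}$.

Let $\tau=1/n$, and let $\zeta$ be a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Let $a^n$ be the mollification of $\zeta(t/\tau)a$ at scale $\sqrt\tau$ in space and $\tau/4$ in time. All its derivatives are bounded, and $\|a^n\|_Z\lesssim\|a\|_Z$. Moreover $a^n\to a$ in $L^2_{loc}(\R^3\times\R)$ and locally uniformly in $\{t>0\}$.

Let $\rho^n$ be the transport of $\rho_0*\varphi_{\sqrt\tau/2}$ by $a^n$. We replace the initial momentum by a force:
\[
v_L^n:=\zeta(t/\tau)e^{t\Delta}m^n,\qquad f^n:=(\partial_t-\Delta)v_L^n=\tau^{-1}\zeta'(t/\tau)e^{t\Delta}m^n.
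\]
The linear system
\begin{equation}\label{app}
\rho^n(\partial_tu^n+a^n\cdot\nabla u^n)-\Delta u^n+\nabla P^n=f^n,\qquad\div u^n=0,\qquad u^n(0)=0
\end{equation}
has smooth coefficients, whose derivatives are bounded on bounded time intervals. By the classical $L^2$ theory, it has a solution with $u^n,\nabla P^n\in C^\infty(\R_+;H^\infty)$, which vanishes for $t\leq\tau$. We normalize $P^n(t)$ in $L^6$. All the pressures in Steps 2 to 4 then have growth $\theta$.

In these steps we drop the index $n$, and we set $\eps=\|a\|_Z$ and $M=\|m\|_V$. We prove that $\|u\|_Z\lesssim M$. Only scales $r\geq\sqrt\tau$ matter. For such $r$ and for $t\leq r^2$, \eqref{flow} shows that $\rho(x,t)\in I_r(x)$. So, after rescaling to $r=1$, \eqref{rho} holds.

\emph{Step 2: the tent norm.} Let $v=v_L-\cA(\rho a\otimes u\,\one_{\{t<1\}})$, and let $p$ be the associated pressure. Put $W=\int_0^t(u-v)$ and $q=\int_0^t(P-p)$. Subtracting the equations for $u$ and $v$ and integrating in time, we get on $(0,1)$
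\[
\rho\partial_tW-\Delta W+\nabla q=v-\rho v .
\]
Lemmas \ref{l:MR} and \ref{l:S}, with \eqref{Y} and \eqref{prod}, give
\[
\|u\|_1\leq\|v\|_1+\|\partial_tW\|_1\lesssim N(v)\lesssim M+\eps\|u\one_{\{t<1\}}\|_T.
\]
Using this at all scales $r\leq\sqrt{t_0}$, we obtain $\|u\one_{\{t<t_0\}}\|_T\lesssim M+\eps\|u\one_{\{t<t_0\}}\|_T$ for every $t_0$. This norm is finite, since $u\in C(\R_+;L^2)$ vanishes near $t=0$. Hence $\|u\|_T\lesssim M$ if $\eps_1$ is small.

\emph{Step 3: second derivatives.} Again let $r=1$. By \eqref{S2}, the restrictions of $f,\nabla f,\partial_tf$ to $t\in(1/4,1)$ have $N$-norm $\lesssim M$. Let $\zeta_1(t)=\zeta(4t)$ and $w=\zeta_1u$. Then
\[
\rho\partial_tw-\Delta w+\nabla(\zeta_1P)=\zeta_1f+\zeta_1'\rho u-\rho\div(a\otimes w).
\]
By \eqref{Y} and Step 2, the $Y$-norm of the right-hand side is $\lesssim M+\eps\|(w,\nabla w)\|_1$. So Lemma \ref{l:MR} gives
\begin{equation}\label{E1}
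\|\one_{\{t>1/2\}}(u,\nabla u,\nabla^2u,\partial_tu,\nabla P)\|_1+|(u,\nabla u)(1)|_1\lesssim M.
\end{equation}

\emph{Step 4: the material derivative.} Write $Du=z+y$, with
\[
z=\partial_tu+\PP\div(a\otimes u),\qquad y=(I-\PP)\div(a\otimes u).
\]
By \eqref{Pdiv}, for $1/2\leq t\leq1$,
\begin{equation}\label{E2}
|Du-z|_1+|\partial_tu-z|_1\lesssim\eps|(u,\nabla u)|_1,\qquad
|\nabla(Du-z)|_1+|\nabla(\partial_tu-z)|_1\lesssim\eps|(\nabla u,\nabla^2u)|_1.
\end{equation}
The same holds for the norm $\|\cdot\|_1$ restricted to this time interval.

We apply $D$ to \eqref{app}. Since $D\rho=0$ and $\Delta y=\nabla\div y$, we obtain
\begin{multline*}
\rho\partial_tz-\Delta z+\nabla(DP-\div y)=\partial_tf+\div(a\otimes f)+[D,\Delta]u+\partial_jP\,\nabla a^j\\
-\rho\div(a\otimes Du)-\rho\div\partial_t(a\otimes u)+\rho\,\PP\div\partial_t(a\otimes u).
\end{multline*}
Both commutators are divergences:
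\begin{align*}
[D,\Delta]u&=-\Delta a^j\partial_ju-2\partial_ka^j\partial_j\partial_ku=-\partial_k(\partial_ka^j\partial_ju)-\partial_j(\partial_ka^j\partial_ku),\\
\partial_jP\,\nabla a^j&=\nabla(a\cdot\nabla P)-\div(a\otimes\nabla P).
\end{align*}
So \eqref{Y} and \eqref{Pdiv} apply to all the terms after $\partial_tf$.

For $1/2\leq t\leq1$, the fields $a,\nabla a$ are $O(\eps)$ in $L^\infty$, and $\nabla^2a,\partial_ta$ are $O(\eps)$ in $L^6$ on unit balls. The last two multiply only $u$ or $\nabla u$, which we estimate in $L^3$ on unit balls by Sobolev's inequality. Let $\zeta_2(t)=\zeta(2t)$. By \eqref{E1} and \eqref{E2}, the source term in the equation for $\zeta_2z$, which includes $\zeta_2'\rho z$, has $Y$-norm
\[
\lesssim M+\eps\|\zeta_2(\nabla Du,\nabla\partial_tu)\|_1\lesssim M+\eps\|\nabla(\zeta_2z)\|_1 .
\]
Lemma \ref{l:MR} therefore gives $|(z,\nabla z)(1)|_1\lesssim M$.

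We now work at time $1$, where $-\Delta u+\nabla P=f-\rho Du$. By \eqref{E1} and \eqref{E2}, $|(Du,\partial_tu)|_1\lesssim M$. Then \eqref{stokes} with $p=2$ gives $|\nabla^2u|_1\lesssim M$, and \eqref{E2} gives $|(\nabla Du,\nabla\partial_tu)|_1\lesssim M$. Thus $f-\rho Du$ is $O(M)$ in $L^6$ on unit balls. By \eqref{stokes} with $p=6$, $u$ is $O(M)$ in $W^{2,6}$ on unit balls, hence in $W^{1,\infty}$. By scaling, $\|u\|_Z\lesssim M$.

\emph{Step 5: the limit.} We restore the index $n$. Along a subsequence, $u^n\rightharpoonup u$ in $L^2_{loc}(\R^3\times\R)$, and $\|u\|_Z\lesssim\|m_0\|_V$.

The flows $\Phi^n_{s,t}$ converge locally uniformly to $\Phi_{s,t}$ for $s>0$, and then for $s=0$ by \eqref{flow}. As they preserve the measure, approximating $\rho_0$ by continuous functions shows that $\rho^n(t)\to\rho(t):=\rho_0\circ\Phi_{0,t}$ in $L^1_{loc}$. So the equations for $\beta(\rho^n)$ pass to the limit, and $\rho^na^n\to\rho a$ strongly in $L^2_{loc}(\R^3\times\R)$. Also $v_L^n\rightharpoonup e^{t\Delta}m_0$ in $L^2_{loc}$, so that $f^n\to m_0\delta_{t=0}$. Hence $\nabla P^n$ converges in $\mathcal D'$ to some $\nabla P$, and \eqref{LIN} holds.

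Finally, let $\phi$ be a test function supported in $\{t<r^2\}$. Step 2 at scale $r$ gives $P^n=p^n+\partial_tq^n$. The last assertions of Lemmas \ref{l:MR} and \ref{l:S} then give
\[
|\langle P^n,\phi(\cdot-x,\cdot)-\phi\rangle|\leq C_\phi(1+|x|)^\theta
\]
uniformly for large $n$. The left-hand side depends only on $\nabla P^n$. So $P$ has growth $\theta$.
\end{proof}

\subsection{The stability estimate}

\begin{prop}\label{p:stab}
There exist $\eps_2\in(0,1/8]$ and $C_2$ with the following property. Let $(\rho,u,P)$ and $(\tilde\rho,\tilde u,\tilde P)$ be $\theta$-solutions of \eqref{LIN} for $(a,m_0)$ and $(\tilde a,\tilde m_0)$. If $\|a\|_Z+\|u\|_Z+\|\tilde a\|_X\leq\eps\leq\eps_2$, then
\[
\|\tilde u-u\|_T\leq C_2\bigl(\|\tilde m_0-m_0\|_V+\eps\|\tilde a-a\|_T\bigr).
\]
If moreover $\tilde a=a$, then $\tilde\rho=\rho$.
\end{prop}

\begin{proof}
We write $\delta u=\tilde u-u$, and similarly for the other quantities.

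\emph{Step 1: the densities.} Set
\[
H(x,t):=|\delta a(x,t)|+\frac1t\int_0^t(t/s)^{1/8}|\delta a(\Phi_{s,t}(x),s)|\,ds .
\]
We apply Hardy's inequality in $L^2(0,r^2)$ along each trajectory. As the flow preserves the measure and satisfies \eqref{flow}, this gives
\begin{equation}\label{H}
\|H\|_T\lesssim\|\delta a\|_T.
\end{equation}
We claim that, for $\phi\in H^1$ with compact support,
\begin{equation}\label{dual}
\Bigl|\int\delta\rho(t)\phi\Bigr|\leq K\,t\int H(t)|\nabla\phi|,
\end{equation}
where $K=\Lambda$ in general, and $K=\omega_{\sqrt t}(x)$ if $\phi$ is supported in $B(x,\sqrt t/4)$.

It is enough to consider smooth $\phi$. For any constant $c$ we have
\[
\partial_t\delta\rho+\div(\delta\rho\,a)=-\div((\tilde\rho-c)\delta a).
\]
Testing with $\phi_s=\phi\circ\Phi_{t,s}$, we get
\[
\int\delta\rho(t)\phi=\int\delta\rho(\tau)\phi_\tau+\int_\tau^t\!\!\int(\tilde\rho-c)\,\delta a\cdot\nabla\phi_s .
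\]
Since $\delta\rho(\tau)=-\div\int_0^\tau(\tilde\rho\tilde a-\rho a)$, the first term on the right is $O(\tau^{1/2-1/8})$, by \eqref{flow}. Letting $\tau\to0$ and changing variables, we get \eqref{dual} with $K$ the supremum of $|\tilde\rho-c|$ on the supports of the $\phi_s$. In the general case we take $c=0$. In the second case these supports lie in $B(x,\sqrt t/2)$, so we take $c\in I_{\sqrt t}(x)$ and use Lemma \ref{l:T}. This proves the claim, and also the last assertion of the proposition.

\emph{Step 2: splitting the density term.} Let $\mu=\delta\rho\,u$ and $D\mu=\partial_t\mu+\div(a\otimes\mu)$. With $F_1=\tilde\rho(\tilde a\otimes\delta u+\delta a\otimes u)$, we have
\begin{equation}\label{diff}
\partial_t(\tilde\rho\,\delta u)-\Delta\delta u+\nabla\delta P=\delta m_0\,\delta_{t=0}-\div F_1-D\mu.
\end{equation}
For $t>0$, $u$ is locally $H^1$ in space-time, so that
\begin{equation}\label{Dmu}
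D\mu=\delta\rho\,Du-u\div(\tilde\rho\,\delta a).
\end{equation}
We use this form of $D\mu$ below the scale $\sqrt t$, and the conservative form above it.

Let $\chi\in C_c^\infty(B(0,1/4))$ be radial and equal to $1$ near $0$. Set $\Gamma_t(x)=-\chi(x/\sqrt t)|x|/(8\pi)$. Then $\Delta^2\Gamma_t=\delta_0-J_t$, where $J_t=t^{-3/2}J_1(\cdot/\sqrt t)$ and $J_1\in C_c^\infty(B(0,1/4))$. With convolutions in $x$, we get in $\mathcal D'(\R^3\times\R)$
\begin{equation}\label{split}
D\mu=\partial_t(J_t*\mu)+\div F_2+\Delta^2\Xi,
\end{equation}
where
\[
F_2:=J_t*(a\otimes\mu),\qquad\Xi:=\partial_t(\Gamma_t*\mu)+\div\bigl(\Gamma_t*(a\otimes\mu)\bigr).
\]
For $t>0$ we have $\Xi=\Gamma_t*D\mu+(\partial_t\Gamma_t)*\mu$. We claim that, at almost every time $t$ and with $B=B(x,\sqrt t)$,
\begin{equation}\label{three}
\begin{gathered}
|J_t*\mu|(x)\lesssim\eps\,\omega_{\sqrt t}(x)H_B,\qquad|F_2|(x)\lesssim\eps\bigl(H(|a|+|u|)\bigr)_B,\\
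\av{\nabla^2\Xi}_B\lesssim\eps\av H_{2B}.
\end{gathered}
\end{equation}
By scaling, let $t=1$. The first two bounds follow from \eqref{dual}, with $\phi$ a component of $J_1(x-\cdot)u$ or of $J_1(x-\cdot)\,a\otimes u$.

For the third one, let $g\in L^2(B)$ have norm $1$. Let $\Psi$ be the convolution of $g$ with a second derivative of $\Gamma_1$ or of $\partial_t\Gamma_t|_{t=1}$. Then $\Psi$ is supported in $2B$ and $\|\Psi\|_{H^2}\lesssim1$. By \eqref{Dmu} and \eqref{dual},
\[
|\langle D\mu,\Psi\rangle|+|\langle\mu,\Psi\rangle|\lesssim\int H\bigl(|\nabla(\Psi Du)|+|\nabla(\Psi u)|\bigr)\lesssim\eps\|H\|_{L^2(2B)}.
\]
Here we used that $u$ and $Du$ are $O(\eps)$ in $H^1(2B)$, and that $H^2\cdot H^1\subset H^1$. This proves \eqref{three}.

Note that $\nabla^2\Xi$ has no part concentrated on $\{t=0\}$, because $|\nabla^2\Gamma_t*\mu|\lesssim\sqrt t$ and $|\nabla^3\Gamma_t*(a\otimes\mu)|\lesssim1/\sqrt t$. From \eqref{three}, \eqref{H} and \eqref{prod} we deduce
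\begin{equation}\label{four}
\|J_t*\mu\|_Y+\|F_1+F_2\|_*+\|\nabla^2\Xi\|_T\lesssim\eps\bigl(\|\delta a\|_T+\|\delta u\|_T\bigr).
\end{equation}
For the first term we used $\omega_{\sqrt t}\leq\omega_1$ on $(0,1)$.

\emph{Step 3: conclusion.} Put $e=\curl\curl\Xi$, so that $\Delta^2\Xi=\nabla\Delta\div\Xi-\Delta e$. Let $v=e^{t\Delta}\delta m_0-\cA(F_1+F_2)$, with pressure $p$, and let $W=\int_0^t(\delta u+e-v)$. Integrating \eqref{diff} in time and using \eqref{split}, we find $\div W=0$ and
\[
\tilde\rho\,\partial_tW-\Delta W+\nabla q=v+\tilde\rho(e-v)-J_t*\mu .
\]
Here $q$ is the time primitive of $\delta P-p+\Delta\div\Xi$, so it has growth $\theta$. By Lemma \ref{l:T}, $\tilde\rho$ satisfies \eqref{rho}. Lemmas \ref{l:MR} and \ref{l:S}, with \eqref{Y} and \eqref{four}, give
\[
\|\delta u\|_1\lesssim\|\delta m_0\|_V+\eps\bigl(\|\delta a\|_T+\|\delta u\|_T\bigr).
\]
By scaling, the left-hand side may be replaced by $\|\delta u\|_T$. This norm is finite, so the last term can be absorbed.
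\end{proof}

\subsection{Proof of Theorem \ref{t:main} for admissible densities}

Let $C=\max(C_1,2C_2)$, and choose $\eps_0$ such that $4C\eps_0\leq\min(\eps_1,\eps_2,1/(2C_2))$. The set of divergence-free fields with $\|a\|_Z\leq C\eps_0$ is closed in $T$. If $\|m_0\|_V\leq\eps_0$, the map $a\mapsto u$ of Proposition \ref{p:lin} sends this set into itself. By Proposition \ref{p:stab} it is a contraction. Its fixed point is the desired solution.

Let $(\tilde\rho,\tilde u,\tilde P)$ be any $\theta$-solution of \eqref{INS} with data $(\rho_0,\tilde m_0)$ and $\|\tilde u\|_X\leq2C\eps_0$. Proposition \ref{p:stab}, with $a=u$ and $\tilde a=\tilde u$, gives $\|\tilde u-u\|_T\leq2C_2\|\tilde m_0-m_0\|_V$. If $\tilde m_0=m_0$, then $\tilde u=u$, hence $\tilde\rho=\rho$ and $\nabla\tilde P=\nabla P$. \qed

\begin{rem}
For small enough data, the solution constructed in \cite{DV} is ours, with $\kappa=1/2$. Indeed, it is a limit of strong solutions $u^k$ with data $(\rho_0,u_0^k)$, where $u_0^k\in H^1$ tends to $u_0$ in $U_\alpha$. These satisfy $u^k\in C(\R_+;H^1)$, and $\sqrt t\,\nabla^2u^k$ is bounded in $L^2$ on bounded time intervals \cite{PZZ}. So $t_0\mapsto\|u^k\one_{\{t<t_0\}}\|_X$ is continuous and vanishes at $0$. The proof of Proposition \ref{p:stab} applies on any interval $(0,t_0)$. By continuity in $t_0$, $u^k$ is thus our solution for the momentum $\PP(\rho_0u_0^k)$. The Lipschitz estimate identifies the limit.
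\end{rem}

\section{The proof of admissibility}\label{s:adm}

We prove Proposition \ref{p:adm}. Implied constants no longer depend on $L$.

Let $\psi$ be a dipole associated with $B_0=B(x_0,R)$. Set $R_j=2^jR$ and $B_j=B(x_0,R_j)$. Set $A_0=B_1$, and $A_j=B_{j+1}\setminus B_j$ for $j\geq1$. Let $d_j=d(x_0,R,R_j)$ be the quantity of Lemma \ref{l:growth} in the Appendix. Then
\begin{equation}\label{decay}
\|\nabla\psi\|_{L^2}\leq C_0R^{-3/2},\qquad\|\nabla\psi\|_{L^2(\R^3\setminus B_j)}\leq C_0d_jR_j^{-3/2}.
\end{equation}
Indeed, let $F\in L^2$ and let $q\in\dot H^1$ solve $\cL q=\div F$. Then $\|\nabla q\|_{L^2}\leq\Lambda\|F\|_{L^2}$ and
\[
\int F\cdot\nabla\psi=\int qg\leq C_0\av{\nabla q}_{B_0}.
\]
This gives the first bound. If $F$ vanishes on $B_j$, Lemma \ref{l:growth} applies to $q$ and gives the second one. Consequently
\begin{equation}\label{ann}
\int_{A_j}\omega_r|h||\nabla\psi|\leq C_0d_j\av{\omega_rh}_{B_{j+1}}.
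\end{equation}
If $r\leq\ell\leq R$, then $\omega_r\leq\omega_{2\ell}(y)$ on $B(y,\ell)$. Averaging over $y$ gives
\begin{equation}\label{sparse}
\av{\omega_rh}_{B_{j+1}}\leq C_0\av{\omega_{2\ell}}_{B_{j+2}}|h|_\ell .
\end{equation}
We denote by $\mathcal I$ the left-hand side of \eqref{A1} and \eqref{A2}.

\subsection*{Case (i)}
We may assume that $\rho_+\neq\rho_-$. Let $\Sigma_r$ be the $r$-neighbourhood of $\partial\Omega$. We have $\omega_r\leq\Lambda\one_{\Sigma_r}$, hence $\av{\omega_{2\ell}}_{B_{j+2}}\lesssim(\ell/R_j)^{1/2}$.

Cover $A_j$ by a bounded number of balls of radius $R_j/4$ centred in $A_j$. Lemma \ref{l:strip}(2) and \eqref{decay}, with $d_j\leq2^{j(1-\gamma)}$, give
\[
\|\nabla\psi\|_{L^2(A_j\cap\Sigma_r)}\lesssim(r/R_j)^{1/2}\,2^{j(1-\gamma)}R_j^{-3/2}.
\]
By the Cauchy--Schwarz inequality and \eqref{sparse}, for $r\leq\ell\leq R$,
\[
\mathcal I\lesssim\sum_{j\geq0}2^{j(1-\gamma)}\frac{\sqrt{r\ell}}{R_j}|h|_\ell\lesssim\frac{\sqrt{r\ell}}R|h|_\ell .
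\]
The series converges however small $\gamma$ is, which is why the jump may be arbitrary. Taking $\ell=R$ gives \eqref{A1} for large $L$. Taking $\ell=r$ gives \eqref{A2} with $\theta=\gamma/2$.

\subsection*{Case (ii)}
By scaling, we may assume that $\rho_0$ is constant outside $B(0,1)$. Then $\omega_r$ vanishes outside $B(0,1+r)$. Let $\bar\omega(r)=\sup\omega_r$, and choose $r_0\leq1/4$ such that $\bar\omega(r)\leq c/|\log r|$ for $r\leq r_0$, where $c=c(\Lambda)$. Lemma \ref{l:strip}(1) and \eqref{decay} give
\[
\mathcal I\leq C_0\bar\omega(r)(1+r)^{1/2}R^{-2}\|h\|_{L^2(B(0,1+r))}.
\]
For $1\leq r\leq R$ this is at most $C_0(r/R)^2|h|_r$, which proves \eqref{A2} with $\theta=\gamma/2$.

For $R\geq\max(r_0,Lr)$ it is at most $C(r_0)\bar\omega(r)((1+r)/R)^{1/2}|h|_R$. If $R\leq\sqrt L$, then $r\leq L^{-1/2}$. Otherwise $(1+r)/R\leq2L^{-1/2}$. In both cases \eqref{A1} holds for large $L$.

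It remains to treat $Lr\leq R<r_0$. Let $J$ be the last index with $R_J\leq r_0$. If $c$ is small, then $d_j\leq|\log R|^{1/2}|\log R_j|^{-1/2}$ for $j\leq J$. Hence $\sum_{j\leq J}d_j\leq C_0|\log R|$. We use \eqref{ann} for $j\leq J$, and \eqref{decay} outside $B_{J+1}$. Since $r\leq R$,
\[
\mathcal I\leq\bar\omega(r)\bigl(C_0|\log R|+C(r_0)|\log R|^{1/2}\bigr)|h|_R\leq\bigl(C_0c+C(r_0)|\log r|^{-1/2}\bigr)|h|_R.
\]
As $r\leq1/L$, \eqref{A1} holds if $C_0c\leq\eta/2$ and $L$ is large.

\subsection*{Case (iii)}
Let $\sigma=\max(s,\kappa)\in(0,1)$ and $c=c(\Lambda,s,\kappa)$. Since $\omega_r(x)\leq\omega_{2r}$ on $B(x,r)$, the assumption implies $\omega_r\leq3c$ everywhere. So $d(x,R,R')\leq(R'/R)^{\sigma/2}$ if $c$ is small. By Lemma \ref{l:growth} and Caccioppoli's inequality, $\theta=1-\sigma$ is then a Liouville exponent.

For $r\leq\ell\leq R$ we have $\av{\omega_rh}_{B_{j+1}}\lesssim c(\ell/R_j)^\sigma|h|_\ell$. This follows from \eqref{sparse} if $\sigma=s$, and from the definition of $|h|_\ell$ if $\sigma=\kappa$. Summing \eqref{ann} gives
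\[
\mathcal I\leq C(\Lambda,\sigma)\,c\,(\ell/R)^\sigma|h|_\ell.
\]
Taking $\ell=R$ gives \eqref{A1} for small $c$, and taking $\ell=r$ gives \eqref{A2}. This completes the proofs of Proposition \ref{p:adm} and Theorem \ref{t:main}. \qed

\section{The proof of optimality}\label{s:sharp}

We prove Theorem \ref{t:sharp}. If \eqref{loghol} holds, case (ii) applies to all of $\mathcal C_c$ for small $c$. Assume that \eqref{loghol} fails.

\emph{Step 1: the density.} For $k\geq2$, choose $r_k\leq64^{-k}$ such that $\varpi(r_k)\log(1/r_k)\to\infty$. Put $R_k=r_k^{-1/2}$, $x_k=2^{-k}e_1$ and $\epsilon_k=c'\varpi(r_k)$. Then $\epsilon_k\to0$ and $\epsilon_k\log R_k\to\infty$. Fix $\chi\in C_c^\infty(B(0,1);[0,1])$ equal to $1$ on $B(0,1/2)$, and set
\[
\rho_0(x)=1+\sum_k\varrho_k\Bigl(\frac{x-x_k}{r_k}\Bigr),\qquad\varrho_k=\partial_1\alpha_k,\qquad\alpha_k(y)=\epsilon_k\chi(y/R_k)\sin y_1 .
\]
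The terms are supported in the disjoint balls $B(x_k,8^{-k})$. By concavity, $\varpi(r_k)\min(1,d/r_k)\leq\varpi(d)$ for all $d>0$. So $\rho_0\in\mathcal C_c$ if $c'$ is small.

Suppose that $\theta,\eps_0,C$ as in the statement exist. They also serve for all translates and dilates of $\rho_0$. We fix a large $k$, pass to the variable $(x-x_k)/r_k$, and drop the index $k$. Now $\rho_0=1+\varrho+\varrho'$, where $\varrho'$ gathers the other terms. Its support is at distance at least $R$ from $B(0,R)$, and
\begin{equation}\label{far}
\int\frac{|\varrho'(y)|}{|x-y|^3}\,dy\lesssim\sum_j8^{-3j}2^{3j}\lesssim1\quad\hbox{for }\ x\in B(0,R).
\end{equation}
Here and below, the constants do not depend on $k$.

\emph{Step 2: linearization.} Set
\[
h(x)=\chi(2x/R)\frac{x_2x_3}{1+|x|^2},\qquad w_0=-\curl(h\sin x_1\,e_3),\qquad m=(1-\Delta)w_0.
\]
The field $m$ is the curl of a uniformly bounded field, so $\|m\|_{\BMO}\lesssim1$. For small $\lambda>0$, let $(\rho,u,P)$ be the solution with momentum $\lambda m$. By Lemma \ref{l:T}, on bounded time intervals $\rho-1$ is supported in a fixed ball, and $\rho\to\rho_0$ uniformly as $\lambda\to0$. The distribution
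\[
P+\partial_t\Delta^{-1}\div((\rho-1)u)+\Delta^{-1}\div\div(\rho u\otimes u)
\]
is harmonic in $x$ and has growth $\theta<1$. So it does not depend on $x$, and
\[
\partial_t\bigl(u+\PP((\rho-1)u)\bigr)-\Delta u=\lambda m\,\delta_{t=0}-\PP\div(\rho u\otimes u).
\]
A weak limit $U$ of $u/\lambda$ satisfies $|U|\lesssim t^{-1/2}$ and
\[
\partial_t\bigl(U+\PP((\rho_0-1)U)\bigr)-\Delta U=m\,\delta_{t=0}.
\]
Hence $w=\int_0^\infty e^{-t}U\,dt$ satisfies
\begin{equation}\label{res}
\|w\|_{L^\infty}\lesssim1,\qquad w_1:=w-w_0=-\cK*\bigl((\varrho+\varrho')w\bigr),
\end{equation}
where $\cK$ is the kernel of $(1-\Delta)^{-1}\PP$:
\[
\cK(x)=\frac{e^{-|x|}}{4\pi|x|}I+\nabla^2\frac{1-e^{-|x|}}{4\pi|x|}.
\]
We have $|\cK|\lesssim|x|^{-1}(1+|x|)^{-2}$ and $|\nabla\cK|\lesssim|x|^{-2}(1+|x|)^{-2}$.

\emph{Step 3: the contradiction.} By \eqref{res} and \eqref{far}, we have $|w_1|\lesssim1$ and $|\nabla w_1|\lesssim\epsilon+R^{-1}$ on $B(0,R)$. Since $\varrho w_1=\partial_1(\alpha w_1)-\alpha\partial_1w_1$, it follows that
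\[
|\cK*(\varrho w_1)(0)|\lesssim\epsilon+\epsilon(\epsilon+R^{-1})\log R.
\]
Using \eqref{res} and \eqref{far} once more, we get
\begin{equation}\label{upper}
|\cK*(\varrho w_0)(0)|\lesssim1+(\epsilon+R^{-1})\,\epsilon\log R.
\end{equation}
On the other hand, $\varrho w_0=\epsilon h\cos^2x_1\,e_2+O(\epsilon(1+|x|)^{-1})$. For $|x|\geq1$ we have
\[
\cK_{32}(x)=\frac{3x_2x_3}{4\pi|x|^5}+O(e^{-|x|/2}).
\]
So the third component of $\cK*(\varrho w_0)(0)$ is at least
\[
\frac{3\epsilon}{4\pi}\int_{1\leq|x|\leq R/4}\frac{x_2^2x_3^2\cos^2x_1}{|x|^5(1+|x|^2)}\,dx-O(\epsilon)\gtrsim\epsilon\log R.
\]
This contradicts \eqref{upper} as $k\to\infty$. \qed

\begin{rem}
The same proof works with $r_k=1$ and centres $x_k$ that are far enough apart, provided $\epsilon_k\to0$ and $\epsilon_k\log R_k\to\infty$. The density is then smooth and tends to $1$ at infinity. So the condition at infinity in (ii) cannot simply be dropped.
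\end{rem}

\section{Appendix}

The first lemma is a version of Campanato's classical iteration.

\begin{lemma}\label{l:growth}
If $\cL q=0$ in $B(x,R')$ and $R\leq R'$, then $\av{\nabla q}_{B(x,R)}\leq C_0\,d(x,R,R')\av{\nabla q}_{B(x,R')}$, where
\[
d(x,R,R'):=\min\Bigl\{(R'/R)^{1-\gamma},\ \exp\Bigl(C_0\int_R^{R'}\omega_s(x)\frac{ds}s\Bigr)\Bigr\}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{DGN} and the inequalities of Caccioppoli and Poincar\'e.

For the second one, let $\lambda$ be a small absolute constant. Put $B_k=B(x,\lambda^kR')$ and
\[
o_k=\omega_{\lambda^kR'}(x),\qquad n_k=|(\nabla q)_{B_k}|,\qquad e_k=\osc(\nabla q,B_k).
\]
The harmonic function $\bar q$ that agrees with $q$ on $\partial B_k$ satisfies $\av{\nabla(q-\bar q)}_{B_k}\leq C_0o_k\av{\nabla q}_{B_k}$. For small $\lambda$, it also satisfies $\osc(\nabla\bar q,B_{k+1})\leq\frac12\osc(\nabla\bar q,B_k)$. Hence
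\[
e_{k+1}\leq\tfrac12e_k+C_0o_k(n_k+e_k),\qquad n_{k+1}\leq n_k+\lambda^{-3/2}e_k.
\]
So $y_k=n_k+2\lambda^{-3/2}e_k$ satisfies $y_{k+1}\leq(1+C_0o_k)y_k$. We iterate, and we compare $\sum o_k$ with the integral, using that $\omega_s(x)$ increases with $s$.
\end{proof}

The second part of the next lemma says that the energy does not concentrate near a Lipschitz interface. It is closely related to the main result of \cite{EFV}. We give a direct proof.

\begin{lemma}\label{l:strip}
Let $-\cL\psi=g$ in $B(x,2R)$, and let $\cE=\int_{B(x,2R)}(|\nabla\psi|^2+R^2g^2)$.
\begin{enumerate}
\item For $y\in B(x,R)$ and $\ell\leq R$, we have $\int_{B(y,\ell)}|\nabla\psi|^2\leq C_0(\ell/R)\cE$.
\item Let $\rho_0$ be as in {\rm(i)}, with $\rho_+\neq\rho_-$. Then $\int_{\Sigma_r\cap B(x,R)}|\nabla\psi|^2\leq C(r/R)\cE$ for all $r>0$, where $C$ depends only on $\rho_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
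We may assume that $\psi$ has mean zero on $B(x,2R)$.

(1) We may assume that $\ell\leq R/4$. By local boundedness \cite[Theorem 8.17]{GT} and Poincar\'e's inequality, $\psi^2\leq C_0\cE/R$ on $B(x,3R/2)$. Caccioppoli's inequality gives
\[
\int_{B(y,\ell)}|\nabla\psi|^2\leq C_0\int_{B(y,2\ell)}(\ell^{-2}\psi^2+\ell^2g^2)\leq C_0(\ell/R)\cE.
\]

(2) We may assume that $r\leq R/2$. First let $\Omega=\{x_3>\Upsilon(x_1,x_2)\}$. By scaling, let $R=\cE=1$. We have
\[
\Sigma_r\subset\Sigma:=\{|x_3-\Upsilon|<(1+\|\nabla\Upsilon\|_{L^\infty})r\}.
\]
Let $\tilde b$ be the Lipschitz function that equals $b$ outside $\Sigma$ and is affine in $x_3-\Upsilon$ on $\Sigma$. Then $\partial_3\tilde b=c_*r^{-1}\one_\Sigma$, for a constant $c_*\neq0$.

Let $\chi\in C_c^\infty(B(x,2))$ be equal to $1$ on $B(x,1)$. Put $G=\psi\nabla\chi$ and
\[
k=\div(b\chi\nabla\psi)=b\nabla\chi\cdot\nabla\psi-\chi g.
\]
Both are supported in $B(x,2)$, and $\|G\|_{H^1}+\|k\|_{L^2}\lesssim1$. Let $\Psi\in\dot H^1(\R^3)$ be such that $U=\nabla\Psi-G$ solves $\div(\tilde bU)=k$. Then $\|U\|_{L^2}\lesssim1$, and $U\in H^1$ because $\tilde b$ is Lipschitz. Testing with $U_3$, we get the Rellich identity
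\[
\frac12\int\partial_3\tilde b\,|U|^2=\int kU_3-\int\tilde b\,U\cdot(\nabla G_3-\partial_3G).
\]
Hence $\|U\|_{L^2(\Sigma)}^2\lesssim r$.

Now $\chi\nabla\psi=U+\nabla(\chi\psi-\Psi)$ and $\cL(\chi\psi-\Psi)=\div((\tilde b-b)U)$. The energy estimate gives $\|\nabla(\chi\psi-\Psi)\|_{L^2}\lesssim\|U\|_{L^2(\Sigma)}$. This proves (2) for epigraphs.

Let $\Omega$ be bounded. There is $r_0>0$ such that $\Omega$ coincides with a rotated Lipschitz epigraph, with a uniform constant, in each ball of radius $4r_0$ that meets $\partial\Omega$. So (2) holds for $R\leq2r_0$.

For $R>2r_0$, put $\ell=\max(r,r_0)\leq R/2$. Cover $\Sigma_r\cap B(x,R)$ by a bounded number of balls $B(y,\ell)$ with $y\in B(x,R)$. Inequality (2) holds on each of them: trivially if $\ell=r$, and by the previous case if $\ell=r_0$. Together with (1), this gives
\[
\int_{\Sigma_r\cap B(y,\ell)}|\nabla\psi|^2\lesssim\frac r\ell\int_{B(y,2\ell)}(|\nabla\psi|^2+\ell^2g^2)\lesssim\frac rR\,\cE.\qedhere
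\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AG} K. Abe and Y. Giga, Analyticity of the Stokes semigroup in spaces of bounded functions, \emph{Acta Math.} 211 (2013), 1--46.
\bibitem{AF} P. Auscher and D. Frey, A new proof for Koch and Tataru's result on the well-posedness of Navier--Stokes equations in $BMO^{-1}$, arXiv:1310.3783. See also: On the well-posedness of parabolic equations of Navier--Stokes type with $BMO^{-1}$ data, \emph{J. Inst. Math. Jussieu} 16 (2017), 947--985.
\bibitem{BP} J. Bourgain and N. Pavlovi\'c, Ill-posedness of the Navier--Stokes equations in a critical space in 3D, \emph{J. Funct. Anal.} 255 (2008), 2233--2247.
\bibitem{D03} R. Danchin, Density-dependent incompressible viscous fluids in critical spaces, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 133 (2003), 1311--1334.
\bibitem{DM} R. Danchin and P. B. Mucha, A Lagrangian approach for the incompressible Navier--Stokes equations with variable density, \emph{Comm. Pure Appl. Math.} 65 (2012), 1458--1480.
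\bibitem{DV} R. Danchin and I. Vasilyev, Density-dependent incompressible Navier--Stokes equations in critical tent spaces, arXiv:2305.09027.
\bibitem{DW} R. Danchin and S. Wang, Global unique solutions for the inhomogeneous Navier--Stokes equation with only bounded density, in critical regularity spaces, arXiv:2201.11011.
\bibitem{EFV} L. Escauriaza, E. B. Fabes and G. Verchota, On a regularity theorem for weak solutions to transmission problems with internal Lipschitz boundaries, \emph{Proc. Amer. Math. Soc.} 115 (1992), 1069--1076.
\bibitem{FK} H. Fujita and T. Kato, On the Navier--Stokes initial value problem I, \emph{Arch. Rational Mech. Anal.} 16 (1964), 269--315.
\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
\bibitem{HSWZ} T. Hao, F. Shao, D. Wei and Z. Zhang, Global well-posedness of inhomogeneous Navier--Stokes equations with bounded density, arXiv:2406.19907.
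\bibitem{HSWZZ} T. Hao, F. Shao, D. Wei, P. Zhang and Z. Zhang, Global well-posedness and self-similar solution of the inhomogeneous Navier--Stokes system, arXiv:2412.00390.
\bibitem{Hoff} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, \emph{J. Differential Equations} 120 (1995), 215--254.
\bibitem{HN} R. Hu, Q.-H. Nguyen, F. Shao, D. Wei, P. Zhang and Z. Zhang, Solutions of the 3D inhomogeneous incompressible Navier--Stokes system with initial velocity in $VMO^{-1}$, arXiv:2606.20207.
\bibitem{HPZ} J. Huang, M. Paicu and P. Zhang, Global well-posedness of incompressible inhomogeneous fluid systems with bounded density or non-Lipschitz velocity, \emph{Arch. Ration. Mech. Anal.} 209 (2013), 631--682.
\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier--Stokes equations, \emph{Adv. Math.} 157 (2001), 22--35.
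\bibitem{LR} P. G. Lemari\'e-Rieusset, \emph{Recent Developments in the Navier--Stokes Problem}, Chapman \& Hall/CRC, 2002.
\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 1}, Oxford University Press, 1996.
\bibitem{PZZ} M. Paicu, P. Zhang and Z. Zhang, Global unique solvability of inhomogeneous Navier--Stokes equations with bounded density, \emph{Comm. Partial Differential Equations} 38 (2013), 1208--1234.
\bibitem{Z} P. Zhang, Global Fujita--Kato solution of 3-D inhomogeneous incompressible Navier--Stokes system, \emph{Adv. Math.} 363 (2020), 107007.
\end{thebibliography}

\end{document}
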